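\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\DeclareMathOperator{\dist}{dist}

\title{A short proof of White's theorem on nonunique tangent maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
White announced in 1992 that, for a suitable smooth $5$-manifold and an open set of boundary values, every energy minimizing map from the $4$-ball has an isolated singularity with a continuum of tangent maps. We give a short proof. One energy comparison traps the map in a convex strip that spirals toward a closed geodesic of a hyperbolic surface. The method also gives minimizing examples from the $3$-ball to a $4$-manifold.
\end{abstract}

\maketitle

Consider maps from the open unit ball $B=B^m$ to a closed Riemannian manifold $N$. A map $f\in W^{1,2}(B,N)$ is \emph{energy minimizing} if no map with the same trace has smaller energy
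\[
E(f)=\int_B|Df|^2 .
\]
Schoen and Uhlenbeck \cite{SU1} showed that the singular set of such a map has codimension at least three. To study $f$ near a singular point $x$, one forms the dilations
\[
f_r(y)=f(x+ry)
\]
and lets $r\to0$. Limits exist along subsequences, and they are called the \emph{tangent maps} of $f$ at $x$. The issue is whether the limit can depend on the subsequence.

It cannot if $N$ is real analytic and one of the limits is smooth away from the origin (Simon \cite{S1}), or if $m=3$ and $\dim N=2$ (Gulliver and White \cite{GW}). For smooth targets, White \cite{W} constructed a harmonic map from $B^3$ with nonunique tangent maps, and he announced a minimizing example from $B^4$ that persists under perturbation of the boundary values. He deferred the proof of the latter to a separate paper, which to my knowledge has not appeared. Hirsch \cite{H} has since constructed minimizing examples, for the $p$-energy as well. For $p=2$ his argument requires $m\ge7$, and it concerns equivariant boundary values.

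We prove the theorem that White announced, in a slightly sharper form.

\begin{theorem}\label{main}
There are a closed $C^\infty$ Riemannian $5$-manifold $N$ and a nonempty open set $U\subset C^\infty(\partial B^4,N)$ with the following properties.
\begin{enumerate}
\item Every $\phi\in U$ is the boundary map of at least one energy minimizer.
\item Every energy minimizer with boundary map in $U$ has a finite, nonempty singular set. At each singular point it has a continuum of tangent maps, and all its tangent maps there are smooth away from the origin.
\end{enumerate}
\end{theorem}

The proof treats an arbitrary minimizer directly. Thus there is no symmetry reduction, no ordinary differential equation, no candidate map whose minimality must be checked, and no perturbation argument. Changing the proof of one lemma lowers both dimensions:

\begin{theorem}\label{three}
Theorem \ref{main} also holds with $B^3$ in place of $B^4$ and with a closed $4$-manifold as the target.
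\end{theorem}

Several ingredients come from earlier work. Warping a sphere over a surface by a function that is flat along a circle is White's idea \cite{W}. Topping \cite{T}, and after him Engelstein and Mendelson \cite{EM}, used a warping function that decreases along a spiralling geodesic to study symmetric solutions of the heat flow and of the wave map equation. Hirsch \cite{H} used Hardy's inequality together with a nearly constant warping function. Lemma \ref{stab} is the stability inequality of \cite{SU3} with a weight. What is added here is a hyperbolic base, in which the spiral can be thickened to a convex set, and the comparison of Lemma \ref{trap}, which keeps every minimizer in that set.

We use the following classical facts about energy minimizers.
\begin{enumerate}
\item[(F1)] The interior singular set $K$ has Hausdorff dimension at most $m-3$, and is discrete if $m=3$. If the boundary map is smooth, then $K$ is a compact subset of $B$ and $f$ is smooth on $\overline B\setminus K$ \cite{SU1,SU2}.
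\item[(F2)] If $x\in K$ and $r_i\to0$, then a subsequence of the $f_{r_i}$ converges strongly in $W^{1,2}_{\rm loc}(\R^m)$. The limit is nonconstant, is constant on rays from the origin, and minimizes energy in every ball. Near any compact set of regular points of the limit, the maps of the subsequence are eventually smooth and converge uniformly \cite{SU1,L}, \cite[Chapters 2 and 3]{S2}.
\item[(F3)] Minimizers into a circle have no interior singularities \cite{SU1}. Minimizers from a domain in $\R^4$ into the round $S^3$ have only isolated interior singularities \cite{SU3}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma$ be a closed oriented hyperbolic surface with a simple closed geodesic $\gamma$ of length $\log4$. (For instance, double a pair of pants having a boundary curve of that length.) Let $\Hy=\{(a,b):b>0\}$ carry the metric $(da^2+db^2)/b^2$, and let $P\colon\Hy\to\Sigma$ be the universal covering, normalized so that the axis $a=0$ covers $\gamma$. Then
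\begin{equation}\label{deck}
P(4a,4b)=P(a,b).
\end{equation}
For small $\delta>0$, the quotient of the sector $|a|<\delta b$ by this dilation embeds in $\Sigma$ as a tubular neighborhood of $\gamma$. Put $c=4/\delta$ and
\[
T=\{1<a<4,\ b>c\},\qquad Q=\{2\le a\le3,\ b\ge c+2\}.
\]
Then $P$ is injective on $T$, and $P(T)$ misses $\gamma$. The closed set $Q$ is convex in $\Hy$, being the intersection of two half-planes and a horoball. Its image spirals toward $\gamma$, since
\begin{equation}\label{near}
\dist(P(a,b),\gamma)\le 3/b\quad\text{on }Q.
\end{equation}

Next we define the warping function. Choose smooth cutoffs $\chi,\eta\colon\R\to[0,1]$ such that $\chi$ has compact support in $(1,4)$ and equals $1$ on $[2,3]$, while $\eta=0$ on $(-\infty,c+\frac12]$ and $\eta=1$ on $[c+1,\infty)$. Define $\psi\colon\Sigma\to[0,1]$ by
\[
\psi(P(a,b))=\chi(a)\eta(b)e^{-b}\quad\text{for }(a,b)\in T,
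\qquad \psi=0\quad\text{off }P(T).
\]
This function is smooth on all of $\Sigma$. Indeed, every derivative of $\chi(a)\eta(b)e^{-b}$ along the orthonormal frame $b\,\partial_a,\ b\,\partial_b$ is bounded by a polynomial in $b$ times $e^{-b}$. Multiplying by $1-\eta(b-j)$, $j=1,2,\dots$, therefore gives smooth functions with compact support in $P(T)$ that form a Cauchy sequence in every $C^k(\Sigma)$, and their limit is $\psi$.

Let $h=1+\varepsilon\psi$, where $\varepsilon\in(0,1]$ is so small that $|\nabla^2h|\le\frac16$. We also write $h$ for $h\circ P$. All that we need to know about $h$ is that
\begin{gather}
1\le h\le2,\qquad |\nabla^2h|\le\tfrac16,\qquad h=1\text{ on }\gamma,\label{h1}\\
h(a,b)=1+\varepsilon e^{-b}\quad\text{for }2\le a\le3,\ b\ge c+1.\label{h2}
\end{gather}
The target is $N=\Sigma\times S^3$ with the metric $g_\Sigma+h\,g_{S^3}$. A map $f=(u,w)$ into $N$ has energy
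\[
E(u,w)=\int_B|Du|^2+h(u)|Dw|^2 .
\]

Let $U$ consist of the smooth maps $\phi=(\phi_1,\phi_2)\colon\partial B\to N$ such that $\phi_1$ takes values in $P(\operatorname{int}Q)$ and $\phi_2$ has nonzero degree. This set is nonempty and open, even in the uniform topology. The extension $\phi(x/|x|)$ has finite energy, so the direct method produces a minimizer. This proves assertion (1).

From now on $f=(u,w)$ is any minimizer with boundary map in $U$, and $K$ is its singular set. Since $\phi_2$ has no continuous extension to $\overline B$, the set $K$ is nonempty.

\begin{lemma}\label{stab}
For every $\zeta\in W^{1,2}_0(B)$,
\[
\int_B\zeta^2|Dw|^2\le6\int_B|D\zeta|^2 .
\]
\end{lemma}

\begin{proof}
By Fatou's lemma we may take $\zeta\in C_c^\infty(B)$. For $j=1,\dots,4$, let $X_j=\zeta\,(e_j-(e_j\cdot w)w)$, where the $e_j$ are the standard basis of $\R^4$. Fix $j$ and set $w_t=(w+tX_j)/|w+tX_j|$. Since $X_j\perp w$,
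\[
\tfrac12\bigl(|Dw_t|^2+|Dw_{-t}|^2\bigr)\le\frac{|Dw|^2+t^2|DX_j|^2}{1+t^2|X_j|^2}.
\]
Compare $f$ with $(u,w_{\pm t})$, divide by $t^2$, and let $t\to0$. The result is
\[
\int_Bh(u)\bigl(|DX_j|^2-|X_j|^2|Dw|^2\bigr)\ge0 .
\]
Now $\sum|X_j|^2=3\zeta^2$ and $\sum|DX_j|^2=3|D\zeta|^2+2\zeta^2|Dw|^2$. Summing over $j$ gives $\int h(u)\zeta^2|Dw|^2\le3\int h(u)|D\zeta|^2$, and $1\le h\le2$.
\end{proof}

Because $\dim K<m-2$, the set $\overline B\setminus K$ is connected and simply connected: a polygonal loop in it bounds a cone that misses $K$, for almost every choice of vertex in $B$. Thus $u$ has a smooth lift
\[
\tilde u=(a,b)\colon\overline B\setminus K\to\Hy ,
\]
which we choose so that $\tilde u(\partial B)\subset\operatorname{int}Q$. Note also that almost every line parallel to a coordinate axis misses $K$. So a function that is locally Lipschitz on $\overline B\setminus K$ and has square integrable gradient belongs to $W^{1,2}(B)$. This justifies the competitors and test functions below.

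\begin{lemma}\label{trap}
The lift $\tilde u$ takes all its values in $Q$.
\end{lemma}

\begin{proof}
Let $\pi\colon\Hy\to Q$ be the nearest point projection, and let $d=\dist(\cdot,Q)$. Both are $1$-Lipschitz, since $Q$ is convex and $\Hy$ is simply connected and negatively curved. We need two pointwise estimates.

First, the pair $(\pi,d)\colon\Hy\to\Hy\times\R$ is also $1$-Lipschitz. It suffices to bound its derivative almost everywhere, and in the interior of $Q$ there is nothing to prove. Let $z\notin Q$ be a point of differentiability, and let $\nu$ be the unit tangent at $z$ to the geodesic from $\pi(z)$ to $z$. Then $D\pi(\nu)=0$ and $\nabla d=\nu$. For $\xi=s\nu+\xi'$ with $\xi'\perp\nu$, it follows that
\[
|D\pi(\xi)|^2+|Dd(\xi)|^2\le|\xi'|^2+s^2=|\xi|^2 .
\]

Second,
\begin{equation}\label{taylor}
h(\pi(z))\le h(z)+\tfrac1{12}d(z)^2\qquad\text{for all }z\in\Hy .
\end{equation}
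To see this, let $z\notin Q$. The upward vertical ray from $\pi(z)$ stays in $Q$, so the geodesic from $\pi(z)$ to $z$ starts at an angle of at least $90^\circ$ to it. By \eqref{h2}, $\nabla h$ points straight down at $\pi(z)$. Hence $h$ has nonnegative initial derivative along this geodesic. Its second derivative is at least $-\frac16$ by \eqref{h1}, and \eqref{taylor} follows.

Now let $\rho=d\circ\tilde u$, which vanishes near $\partial B$, and let $\hat u=P\circ\pi\circ\tilde u$, which equals $u$ near $\partial B$. The first estimate gives $|D\hat u|^2+|D\rho|^2\le|Du|^2$ almost everywhere. In particular $\rho\in W^{1,2}_0(B)$. By minimality, \eqref{taylor}, and Lemma \ref{stab},
\[
0\le E(\hat u,w)-E(u,w)
\le-\int_B|D\rho|^2+\frac1{12}\int_B\rho^2|Dw|^2
\le-\frac12\int_B|D\rho|^2 .
\]
Therefore $\rho=0$.
\end{proof}

\begin{lemma}\label{escape}
If $x\in K$, then $b(x')\to\infty$ as $x'\to x$ in $B\setminus K$.
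\end{lemma}

\begin{proof}
By Lemma \ref{trap} and \eqref{h2},
\[
E(f)=\int_B\frac{|Da|^2+|Db|^2}{b^2}+(1+\varepsilon e^{-b})|Dw|^2 .
\]
The same formula holds when $b$ is replaced by $b+t\zeta$, with $\zeta\in C_c^\infty(B)$ and $t$ small. Differentiating at $t=0$, we find that the bounded positive function $v=1/b$ satisfies, weakly in all of $B$,
\begin{equation}\label{sub}
\Delta v=v|Du|^2+\frac\varepsilon2e^{-1/v}|Dw|^2\ \ge\ \frac\varepsilon4e^{-1/v}|Df|^2 .
\end{equation}
The inequality uses $v\ge e^{-1/v}$ and $h\le2$.

Let $L=\limsup_{x'\to x}v(x')$. We must show that $L=0$. Since $v$ is subharmonic, the mean value inequality at regular points tending to $x$ shows that the average of $v$ over $B_r(x)$ is at least $L$. Its supremum there tends to $L$ as $r\to0$. Hence the functions $v_r(y)=v(x+ry)$ converge to $L$ in $L^1(B)$.

Suppose that $L>0$. By (F2) we can choose $r_i\to0$ so that $f_{r_i}$ converges to a tangent map $f_\infty$, with $Df_{r_i}\to Df_\infty$ and $v_{r_i}\to L$ almost everywhere in $B$. Inequality \eqref{sub} is invariant under dilation. So for nonnegative $\zeta\in C_c^\infty(B)$, Fatou's lemma gives
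\[
\frac\varepsilon4e^{-1/L}\int_B\zeta|Df_\infty|^2
\le\lim_{i\to\infty}\int_Bv_{r_i}\Delta\zeta=L\int_B\Delta\zeta=0 .
\]
Thus $f_\infty$ is constant, contrary to (F2).
\end{proof}

We can now prove assertion (2). Fix $x\in K$, and let $f_\infty=(u_\infty,w_\infty)$ be any tangent map at $x$. By Lemmas \ref{trap} and \ref{escape} and by \eqref{near}, $f_\infty$ takes values in $\gamma\times S^3$. The metric there is the product metric, because $h=1$ on $\gamma$. Hence $u_\infty$ is a minimizer into the circle $\gamma$, and $w_\infty$ is a minimizer into the round $S^3$. Both are constant on rays. By (F3), $u_\infty$ is smooth, and so it is constant. Also by (F3), $w_\infty$ has no ray of singularities, and so it is smooth away from $0$. Thus every tangent map at $x$ is smooth away from $0$ and has a constant first component.

It follows that $x$ is isolated in $K$. For if $x_i\in K\setminus\{x\}$ tended to $x$, then each dilation $f_{r_i}$ with $r_i=|x_i-x|$ would have a singularity on the unit sphere, contrary to the last statement in (F2). Since $K$ is compact, it is finite.

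Finally, take any point $P(0,s)$ of $\gamma$ and any unit vector $\theta\in\R^m$. The function $r\mapsto b(x+r\theta)$ is continuous for small $r>0$, and it tends to infinity as $r\to0$. So there are radii $r_i\to0$ with $b(x+r_i\theta)=4^is$ for all large $i$. Since $2\le a\le3$, \eqref{deck} gives
\[
u(x+r_i\theta)=P\bigl(4^{-i}a(x+r_i\theta),\,s\bigr)\longrightarrow P(0,s).
\]
By (F2), a subsequence of the $f_{r_i}$ converges to a tangent map, uniformly near $\theta$. The first component of this tangent map is therefore the constant $P(0,s)$. Thus every point of $\gamma$ is the first component of some tangent map at $x$, and we have a continuum of distinct tangent maps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Take $m=3$ and $N=\Sigma\times S^2$, and define the metric and $U$ as before. Minimizing maps $\R^3\to S^2$ have isolated singularities by (F1), which replaces the second part of (F3). The only other step that depends on the dimension is Lemma \ref{stab}. We prove it with an absolute constant $C_0$ in place of $6$, using only $1\le h\le2$. If $\varepsilon$ is chosen so that $|\nabla^2h|\le1/C_0$, the rest of the proof then applies unchanged.

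We use the averaging and hole filling method of Hardt, Kinderlehrer, and Lin \cite{HKL}. Let $\zeta\in C_c^\infty(B)$, $t>0$, and $\kappa>0$. Put
\[
A=\{|\zeta|>t\},\qquad
\sigma=\min\Bigl\{1,\frac{(|\zeta|-t)_+}{\kappa t}\Bigr\},\qquad
z=(1-\sigma)w .
\]
For $q\in\R^3$ with $|q|<\frac12$, let $R_q\colon\overline{B^3}\setminus\{q\}\to S^2$ be the retraction along rays from $q$. Then $|DR_q(p)|\le C/|p-q|$, and $\int_{|q|<1/2}|p-q|^{-2}\,dq\le C$. By Fubini's theorem, there is a $q$ such that $z\ne q$ almost everywhere and
\[
\int_A\frac{|Dz|^2}{|z-q|^2}\le C\int_A|Dz|^2 .
\]
Approximating $R_q(p)$ by $\min\{1,j|p-q|\}R_q(p)$ shows that $R_q\circ z\in W^{1,2}(B,S^2)$, with energy on $A$ at most $C\int_A|Dz|^2$. This map equals $w$ outside $A$. Comparing $f$ with $(u,R_q\circ z)$, we obtain
\[
\int_{\{|\zeta|>t\}}|Dw|^2\le
C_1\int_{\{t<|\zeta|<(1+\kappa)t\}}\Bigl(|Dw|^2+\frac{|D\zeta|^2}{\kappa^2t^2}\Bigr)
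\]
for an absolute constant $C_1$. Multiply by $2t$ and integrate over $t>0$. Since $1-(1+\kappa)^{-2}\le2\kappa$ and $\log(1+\kappa)\le\kappa$, this yields
\[
\int_B\zeta^2|Dw|^2\le2C_1\kappa\int_B\zeta^2|Dw|^2+\frac{2C_1}{\kappa}\int_B|D\zeta|^2 .
\]
The choice $\kappa=1/(4C_1)$ gives the inequality with $C_0=16C_1^2$. Fatou's lemma extends it to $\zeta\in W^{1,2}_0(B)$.
\end{proof}

\section*{Remarks}

The set of tangent maps at a singular point is also a continuum in the topological sense. It is the intersection over $r_0>0$ of the $L^2(B)$-closures of the paths $\{f_r:0<r<r_0\}$. For small $r_0$ these closures are nested, connected, and compact.

Any sufficiently small $\varepsilon>0$ will do, and $U$ does not depend on $\varepsilon$. The metric of $N$ can therefore be taken arbitrarily $C^\infty$-close to the analytic product metric.

Restricting a map from Theorem \ref{three} to a small ball about one of its singular points gives a harmonic map of the kind in \cite[Theorem 2]{W}, with the additional property that it minimizes energy.

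\section*{Open questions}

\noindent\textbf{1.} For minimizers on $B^3$, tangent maps are unique when $\dim N=2$ \cite{GW}, and by Theorem \ref{three} they need not be when $\dim N=4$. What happens when $\dim N=3$?

\smallskip
\noindent\textbf{2.} Our examples survive perturbation of the boundary map, but they rely on a warping function that is flat along $\gamma$. They leave untouched White's question \cite{W} of whether uniqueness holds for a generic metric on the target.

\end{document}
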